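# Goldbach's problem with a polylogarithmic multiplier, and conjectures of Erdős and of Corrádi–Kátai

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large integer $N$ equals $p+bq$ with $p,q$ prime and $b\le(\log N)^{200000}$. We prove Erdős's conjecture that every large $N$ is a sum of two $N^{o(1)}$-smooth numbers, with the smoothness bound $\exp((\log N)^{199/200})$. We also prove the Corrádi–Kátai conjecture $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. All three results follow from one bilinear estimate for the equation $pm+ah=N$. The only non-classical input is the recently proved quasi-Riemann hypothesis.

## 1. Introduction

### Results and earlier work

**Theorem 1.** *Every sufficiently large integer $N$ can be written as*
$$N=p+bq,\qquad p,q\text{ prime},\quad 1\le b\le(\log N)^{200000}.$$
*For each fixed $k\ge251$, every sufficiently large even integer is the sum of a prime and a product of exactly $k$ primes.*

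Goldbach's conjecture asks for $b=1$ when $N$ is even. Chen's theorem [2] gives $b\le q$, with $b$ equal to $1$ or prime. Li and Liu [14] improved this to $b\le q^{0.9}$, and the exponent has since been lowered to about $0.7$; see [6] and the references there. Even for unrestricted $b$, every earlier bound I know of is a positive power of $N$. I also know of no earlier result that prescribes the exact number of prime factors of $N-p$ for all large even $N$. Theorem 6.2 below gives the Hardy–Littlewood asymptotic for almost all $b$ in an explicit family.

**Theorem 2.** *Every sufficiently large integer $N$ is a sum of two positive integers all of whose prime factors are at most $\exp((\log N)^{199/200})$.*

Erdős conjectured that $N^{o(1)}$ is admissible here (see [5]). Balog [1] obtained $N^{\beta}$ for $\beta>4/(9\sqrt e)=0.2695\ldots$. The previous record, due to Jain [9], is $\beta>103/(256\sqrt e)=0.2440\ldots$.

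**Theorem 3.** *For the Liouville function $\lambda$, we have $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$ as $N\to\infty$.*

Corrádi and Kátai [3] conjectured this in 1969. It was known for almost all $N$ (see [13]). For individual $N$, Mangerel [16] proved that the sum has absolute value less than $N-1$ when $N\notin\{2,3,5,10\}$.

### Method and credit

The starting point is the mean square method of Jiang, Lau and Lü [10], which goes back to OpenAI [19] and to Lü, Wang and Wu [15]. One extracts a product of $K$ small primes and removes the cofactor by Cauchy's inequality. The resulting determinant equation is dilated by many shared primes, and one takes a high moment in which divisibility is modelled by independent projective lines.

Hughes [7] gave another proof of the moment bound and allowed small primes of polylogarithmic size. All these papers treat a *fixed* shift. Remark 3 of [15] suggests, without proof, that its theorem on $\mu(p+2)$ extends to large shifts under the quasi-Riemann hypothesis.

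Three things are new here.

1. For the equation $n+ah=N$, the dilated graph splits exactly over the lattices $v_2\equiv\sigma v_1\pmod N$. We compare all these pieces with one random model (§5).
2. We bound the moments of that model using the influence inequality for low-degree functions and only two scales of primes (§4). This lets $K$ grow like a power of $\log N$, which Theorem 2 requires.
3. The major arcs are treated with characters whose moduli are multiples of $N$ (§3). Splitting according to the size of a short polynomial is an idea of Matomäki and Radziwiłł [17]; see [11] for its version with characters.

We use the following theorem once, at the end of §3.

**Quasi-Riemann hypothesis** (OpenAI [20]). *No Dirichlet $L$-function vanishes in $\Re s>11/12$.*

The two preprints [20] give the half-planes $\Re s>7/8$ and $\Re s>11/12$. Some input of this strength is to be expected, since Theorem 2 implies Vinogradov's least non-residue conjecture for primes $N\equiv3\pmod4$. No result of [7, 10, 15, 19] is assumed.

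## 2. The bilinear estimate

Throughout, $N$ is large, $L=\log N$, $e(x)=e^{2\pi ix}$, and $p,q$ denote primes. Arithmetic functions vanish off the positive integers, and $\tau$ is the divisor function. For squarefree $n$ put $\psi(n)=\prod_{p\mid n}(p+1)$.

Given an integer $K$ and real numbers $Y_1,\dots,Y_K$, put
$$Q=L^{K/20},\qquad B=Y_1\cdots Y_{K-1},\qquad Y=BY_K .$$
We call this system *admissible* if
$$250\le K\le L^{1/100},\quad Y_1\ge Q^{10},\quad Y_{s+1}\ge2Y_s,\quad Y_K\ge B^4,\quad Y\le\exp(L^{1/10}).$$
Let $\mathcal P_s$ be the set of primes in $(Y_s,2Y_s]$ that do not divide $N$, and let
$$\mathcal A=\{a_1\cdots a_K:\ a_s\in\mathcal P_s\}.$$
Then $\mathcal A\subset(Y,2^KY]$, $|\mathcal A|\le Y$ and $B\ge Q^{10(K-1)}$. Also
$$|\mathcal P_s|\ge\frac{Y_s}{2\log Y_s},\qquad \frac1{4\log Y_s}\le\sum_{p\in\mathcal P_s}\frac1p\le1.\tag{2.1}$$
The *standard system* has $Y_s=2^{s-1}Q^{10}$ for $s<K$ and $Y_K=B^4$. It is admissible and satisfies $2^{K+1}Y\le L^{3K^2}$.

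**Theorem 4.** *Let $N$ exceed an absolute constant, take an admissible system, and let $N^{10/K}\le P\le N^{1-10/K}$. Let $\beta$ be the indicator of the primes not dividing $N$ in a subinterval of $(P,2P]$. Let $\alpha$ be supported on the integers $m\le N/P$ coprime to $N$, with $|\alpha|\le1$ and*
$$\Big|\sum_{m\le y,\ d\mid m}\alpha(m)\Big|\le\frac NP L^{-K}\qquad(y>0,\ 1\le d\le Q).\tag{2.2}$$
*Put $f=\alpha*\beta$. Then for any complex numbers $|\xi_a|\le1$,*
$$\sum_{h\in\mathbb Z}\Big|\sum_{a\in\mathcal A}\xi_af(N-ah)\Big|\le NL^{-K/50}.$$

We write $X\lesssim X'$ for $|X|\le C^KX'$, where $C$ denotes an absolute constant. The function $f$ is supported on $[1,2N]$, and $|\alpha|*\beta\le K\lesssim1$. We shall prove that
$$\mathcal D:=\sum_h\Big|\sum_a\xi_af(N-ah)\Big|^2\lesssim\frac{NYL}{Q}.\tag{2.3}$$
Only $|h|\le N/Y$ occur. Cauchy's inequality therefore bounds the sum in Theorem 4 by $C^KNL^{1/2-K/40}\le NL^{-K/50}$.

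### Standard tools

**(T1) Plane lattices.** Let $\|\cdot\|$ be the norm with unit ball $[-R_1,R_1]\times[-R_2,R_2]$. A lattice of determinant $\Delta$ has a basis $\mathbf e_1,\mathbf e_2$ attaining its successive minima $\lambda_1\le\lambda_2$. By Minkowski's second theorem and Cramer's rule,
$$\frac{\Delta}{2R_1R_2}\le\lambda_1\lambda_2\le\frac{\Delta}{R_1R_2},\qquad |n_i|\le\frac{2\|n_1\mathbf e_1+n_2\mathbf e_2\|}{\lambda_i}.$$
Hence there are $O(1+\epsilon/\lambda_1+\epsilon^2R_1R_2/\Delta)$ lattice points of norm at most $\epsilon$. Of these, $O(1+\epsilon^2R_1R_2/\Delta)$ are primitive, since only $\pm\mathbf e_1$ can be primitive when $\epsilon<\lambda_2$.

**(T2) Bilinear phases.** Suppose $(u,r)=1$ and $|\theta-u/r|\le r^{-2}$. Then the matrix $(e(\theta mn))_{|m|\le A_1,\,|n|\le A_2}$ has squared norm $O(A_1A_2/r+A_1+A_2+r)$. This follows from the large sieve on cutting the range of $m$ into blocks of length $r/2$.

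**(T3) Kloosterman sums.** By completion and Weil's bound, for any interval $I$, real $\theta$ and integer $j$,
$$\sum_{n\in I,\ (n,u)=1}e\Big(\theta n+\frac{j\bar n}u\Big)\ll\Big(1+\frac{|I|}u\Big)u^{1/2}(j,u)^{1/2}\tau(u)\log 2u .$$

**(T4) The fundamental lemma** [12, Theorem 18.11]. Sift a nonnegative sequence by a set of primes $p\le z$, with local densities at most $\min(\frac12,\frac1{p-1})$. For $u\ge1$, the sifted sum is its expected value times $1+O(u^{-u/2})$. There is a further error bounded by the sum of the absolute remainders to moduli at most $z^u$.

We also use Vaughan's identity, the Bombieri–Vinogradov theorem, and the prime number theorem with the classical error term, including its forms for $\mu$ and $\lambda$. See [4, 8].

## 3. The determinant equation and the major arcs

Expand (2.3) as a sum over $a,c\in\mathcal A$, with $n=N-ah$ and $n'=N-ch$. There are at most $KY^2Q^{-10}$ pairs with $(a,c)>1$, and each contributes $\lesssim N/Y$. When $(a,c)=1$, such an $h$ exists if and only if
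$$cn-an'=N(c-a).$$

Let $\mathfrak M\subset\mathbb R/\mathbb Z$ be the set of points within $Q/Y$ of a fraction with denominator at most $Q$. Its measure is at most $2Q^3/Y$. Let $\mathfrak m$ be its complement, and put
$$\kappa(j)=\int_{\mathfrak m}e(\theta j)\,d\theta,\qquad\text{so that}\qquad|\kappa(j)|\le\min\big(1,\ 1_{j=0}+2Q^3/Y\big).\tag{3.1}$$
When $cn\equiv an'\pmod N$, write $t=(cn-an')/N$, and detect $t=c-a$ by an integral. This gives
$$\mathcal D=\mathcal D_{\mathfrak m}+\int_{\mathfrak M}G(\theta)\,d\theta+O(C^KNYQ^{-7}),\tag{3.2}$$
where
$$\mathcal D_{\mathfrak m}=\sum_{(a,c)=1}\xi_a\bar\xi_c\sum_{cn\equiv an'\ (N)}f(n)\overline{f(n')}\,\kappa(t-c+a),$$
$$G(\theta)=\sum_{x\bmod N}\Big|\sum_{cn\equiv x\ (N)}\bar\xi_c\,e(-\theta c)f(n)\,e(\theta cn/N)\Big|^2 .$$
We have restored the pairs with $(a,c)>1$ in $G$. Each costs $\lesssim NQ^3/Y$, because a given $n'$ is paired with at most two values of $n$.

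**Proposition 3.1.** $\int_{\mathfrak M}G(\theta)\,d\theta\lesssim NY/Q$.

*Proof.* Write $\theta=u/r+\vartheta$ with $r\le Q$ and $|\vartheta|\le Q/Y$. Split each class modulo $N$ into $r$ classes modulo $rN$. On each of these, $e(ucn/(rN))$ is constant. Next use
$$e(\vartheta cn/N)=1+\int_0^{2N}1_{n>y}\,\frac{2\pi i\vartheta c}{N}\,e(\vartheta cy/N)\,dy,\qquad|\vartheta c|\lesssim Q .$$
By the inequalities of Cauchy and Minkowski,
$$G(\theta)\lesssim Q^3\sup_{y,\ |\xi'_c|\le1}\ \sum_{x\bmod rN}\Big|\sum_{cn\equiv x\ (rN),\ n>y}\xi'_cf(n)\Big|^2 .$$
Here $(c,rN)=(n,N)=1$, so $d=(cn,rN)=(n,r)$ divides $r$. The classes $x$ with a given $d$ contribute
$$\frac1{\varphi(rN/d)}\sum_{\chi\bmod rN/d}|\mathsf C(\chi)\mathsf F(\chi)|^2,\tag{3.3}$$
where
$$\mathsf C(\chi)=\sum_c\xi'_c\chi(c),\qquad\mathsf F(\chi)=\sum_{n>y,\ d\mid n}f(n)\chi(n/d).$$
It suffices to show that (3.3) is $\lesssim NY^2Q^{-8}$. Note that $|\mathsf C|\le Y$ and $\varphi(rN/d)\ge N/L$.

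*Characters with $|\mathsf C(\chi)|\le Y/Q^4$.* These contribute $\lesssim NY^2Q^{-8}$, by orthogonality applied to $\mathsf F$.

*The principal character.* Here
$$\mathsf F(\chi_0)=\sum_p\beta(p)\sum_{m>y/p,\ (m,r)=d}\alpha(m).$$
By Möbius inversion and (2.2), this is $O(NQL^{-K})=O(NQ^{-19})$, which is acceptable.

*The remaining characters.* Let $k=\lfloor L/\log(2^KY)\rfloor$. The polynomial $\mathsf C(\chi)^k$ is supported on integers at most $N$. Its squared coefficients sum to at most $(k!)^KY^k\le(Q^{20}Y)^k$. By orthogonality, the number of $\chi$ with $|\mathsf C(\chi)|>Y/Q^4$ is at most
$$QN(Q^{28}/Y)^k\le Y^2Q^{29k}\le N^{1/K}\le P^{1/10}.$$
We used $Y^k\le N\le(2^KY)^{k+1}$ and $Y\ge Q^{50(K-1)}$.

For nonprincipal $\chi$, the quasi-Riemann hypothesis and the explicit formula [4, Ch. 19] give $\sum_{p\le x}\chi(p)\ll x^{11/12}L^2$ for $x\le 2N$. The modulus is a multiple of $N$, so the condition $p\nmid N$ is automatic. Therefore
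$$\mathsf F(\chi)=\sum_{d\mid m}\alpha(m)\chi(m/d)\sum_{p>y/m}\beta(p)\chi(p)\ll NP^{-1/12}L^2 .$$
These characters contribute $O(NY^2L^5P^{-1/15})$. This is acceptable because $P\ge\exp(L^{0.99})$ and $Q\le\exp(L^{0.02})$. ∎

It remains to show that $\mathcal D_{\mathfrak m}\lesssim NYL/Q$.

## 4. A random model

Put $J=\lceil L^{1/4}\rceil$ and $T=\lceil L^{2/5}\rceil$, so that $Q^5\le J^K\lesssim Q^5$. In this section $H,R_1,R_2$ are any positive numbers with
$$Y^J\le H\le Y^{2J},\qquad R_1R_2=2^{K+6}H,\qquad R_1,R_2\le H^{2/3}.\tag{4.1}$$
In particular $\log H\le3L^{0.35}$. Let $\|\cdot\|$ be as in (T1). Let $\mathcal Z$ be the set of primitive $\mathbf z\in\mathbb Z^2$ with $2^{-K-6}\le\|\mathbf z\|\le1$.

### States and moves

An *array* $\mathbf p$ is a $K\times J$ matrix of distinct primes, with row $s$ taken from $\mathcal P_s$, whose product $\Pi$ lies in $[H,2^{K+1}H]$. A *state* is a pair $x=(\mathbf z,\mathbf p)$ with $\mathbf z\in\mathcal Z$. There are at most $|\mathcal A|^J$ arrays and at most $H^3$ states.

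A *choice* $\mathbf j\in\{1,\dots,J\}^K$ selects one entry in each row. Let $c$ be the product of the selected entries, and put $D=\Pi/c$. The choice is *allowed* if $H/Y\le D<2H/Y$. Define
$$\Gamma(\mathbf z,D)=\{\mathbf y\in\mathbb Z^2:\ D\mid\det(\mathbf z,\mathbf y)\}.$$
This lattice has index $D$. It equals $\Gamma(\mathbf z',D)$ for each $\mathbf z'\in\mathcal Z$ that it contains.

There is a *move* from $x$ to a state $x'=(\mathbf z',\mathbf p')$ if $\mathbf p'$ differs from $\mathbf p$ exactly in the positions of an allowed choice, and $\mathbf z'\in\Gamma(\mathbf z,D)$. Write $a_1,\dots,a_K$ for the new entries, and put
$$b=a_1\cdots a_{K-1},\qquad a=ba_K,\qquad t=\det(\mathbf z,\mathbf z')/D .$$
Then $Dac$ is squarefree. Define
$$\mathcal K(x,x')=J^{-K}\xi_a\bar\xi_c\,\kappa(t-c+a)$$
for moves, and $\mathcal K(x,x')=0$ otherwise. This kernel is Hermitian.

A move is *exact* if $t=c-a$, that is, if $\det(\mathbf z,\mathbf z')=\Pi-Da$.

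Fix $x$, an allowed choice, and any $a\in\mathcal A$. At most $1+2/\|\mathbf z\|\lesssim1$ vectors $\mathbf z'\in\mathcal Z$ have a given determinant with $\mathbf z$. Also $|\mathcal Z\cap\Gamma(\mathbf z,D)|\lesssim Y$ by (T1). So (3.1) and (2.1) give
$$\sum_{\mathbf z'\in\mathcal Z\cap\Gamma(\mathbf z,D)}|\kappa(t-c+a)|\lesssim Q^3,\qquad\text{and hence}\qquad\sum_{x'}\frac{|\mathcal K(x,x')|}{a}\lesssim Q^3.\tag{4.2}$$

Call $x$ *good* if it satisfies the following two conditions, and *bad* otherwise.

* **(G1)** For every allowed choice, all nonzero vectors of $\Gamma(\mathbf z,D)$ have norm greater than $Y^{-3/4}$.
* **(G2)** No nonzero $\mathbf y\in\mathbb Z^2$ with $\|\mathbf y\|\le2/Y_K$ satisfies $\det(\mathbf z,\mathbf y)=\tilde D\tilde b-Db$, where $D,\tilde D$ come from choices and $b,\tilde b\in\mathcal P_1\cdots\mathcal P_{K-1}$.

**Lemma 4.1.** *Each array occurs in $\lesssim H/B$ bad states.*

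*Proof.* Let $1/Y\le\epsilon\le1$ and $k\in\mathbb Z$. We claim that $\lesssim\epsilon HL$ vectors $\mathbf z\in\mathcal Z$ admit an integer vector $\mathbf y\ne0$ with $\|\mathbf y\|\le\epsilon$ and $\det(\mathbf z,\mathbf y)=k$.

We may assume $|k|\le H^2$. Write $\mathbf y=d\mathbf y_0$ with $\mathbf y_0$ primitive. Then $d\mid k$, and for $k=0$ we may take $d=1$. Each $\mathbf y$ accounts for at most $3/\|\mathbf y_0\|$ vectors $\mathbf z$. Since $\|\mathbf y_0\|\ge H^{-2/3}$, dyadic summation and (T1) give
$$\sum_{\|\mathbf y_0\|\le\epsilon/d}\|\mathbf y_0\|^{-1}\lesssim H^{2/3}+\epsilon H/d .$$
There are $O(H^{1/12})$ values of $d$, and $H^{3/4}\le\epsilon H$. Summing over $d$ proves the claim.

For (G1), take $\epsilon=Y^{-3/4}$. For each choice, $k$ is one of $\lesssim Y^{1/4}$ multiples of $D$. This gives $\lesssim Q^5HLY^{-1/2}$ vectors.

For (G2), take $\epsilon=2/Y_K$. There are at most $(J^KB)^2$ values of $k$. This gives $\lesssim Q^{10}HLB^{-2}$ vectors. Both bounds are $\lesssim H/B$. ∎

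A *line modulo $p$* is a one-dimensional subspace of $\mathbb F_p^2$. We write $\mathbf z\in\ell$ if the reduction of $\mathbf z$ lies on the line $\ell$.

**Lemma 4.2.** *Let $x$ be good.*

*(a) For each $p\in\mathcal P_K$ and each line $\ell$ modulo $p$,*
$$\sum_{x':\ a_K=p,\ \mathbf z'\in\ell}|\mathcal K(x,x')|\lesssim Q^{-5}.$$

*(b) Fix $b$, and a line $\ell_p$ for each $p\mid b$. Then*
$$\sum_{x':\ a/a_K=b,\ \mathbf z'\in\ell_p\ \forall p\mid b}\frac{|\mathcal K(x,x')|}{a_K}\lesssim\frac{Q^3}b.$$

*Proof.* (a) For each $\mathbf j$ and $b$, the vector $\mathbf z'$ is primitive in a fixed lattice of index $Dp$. So it takes $\lesssim B$ values. The inexact moves therefore contribute $\lesssim B^2Q^3/Y\le Q^{-5}$.

Now take two exact moves, with vectors $\mathbf z'$ and $\tilde{\mathbf z}$. Both lie on $\ell$, and both have determinant $\Pi\not\equiv0\pmod p$ with $\mathbf z$. Hence they are congruent modulo $p$. The vector $\mathbf y=(\mathbf z'-\tilde{\mathbf z})/p$ has $\|\mathbf y\|\le2/Y_K$ and $\det(\mathbf z,\mathbf y)=\tilde D\tilde b-Db$.

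By (G2), $\mathbf y=0$, and so $Db=\tilde D\tilde b$. Since $D=(Db,\Pi)$, the two moves coincide. Thus exact moves contribute at most $J^{-K}\le Q^{-5}$.

(b) For each $\mathbf j$ and $a_K$ there are $\lesssim Y/b$ vectors $\mathbf z'$. So the inexact moves contribute $\lesssim Q^3/b$.

For fixed $\mathbf j$, an exact move is determined by $\mathbf z'$. As in (a), two such vectors are congruent modulo $b$. Their difference divided by $b$ lies in $\Gamma(\mathbf z,D)$ and has norm at most $2/b$. By (T1) and (G1), the number of exact moves for this $\mathbf j$ is
$$\lesssim1+Y^{3/4}/b+Y/b^2\lesssim Y_K/b.$$
Each contributes at most $J^{-K}/Y_K$. Now sum over $\mathbf j$. ∎

The next lemma is the source of cancellation. Its proof follows [10, §6].

**Lemma 4.3.** *For functions $\phi,\phi'$ on the good states, with $\|\phi\|^2=\sum_x|\phi(x)|^2/\psi(\Pi)$,*
$$\sum_{x,x'}\frac{\mathcal K(x,x')}{\psi(Dac)}\,\overline{\phi(x)}\,\phi'(x')\lesssim Q^{-1}\|\phi\|\,\|\phi'\| .$$

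*Proof.* The factor $J^{-K}$ averages over choices, so we may fix $\mathbf j$. Group the states for which $\mathbf j$ is allowed according to their unselected entries and the lattice $\Gamma=\Gamma(\mathbf z,D)$. Moves stay within a group. By Cauchy's inequality it suffices to treat one group containing a good state.

Index this group by pairs $(\mathbf z,c)$, extend $\phi,\phi'$ by zero, and drop the common factor $1/\psi(D)$. We must bound
$$\sum_{(a,c)=1}\ \sum_{\mathbf z,\mathbf z'\in\mathcal Z\cap\Gamma}\frac{\xi_a\bar\xi_c\,\kappa(t-c+a)}{\psi(a)\psi(c)}\,\overline{\phi(\mathbf z,c)}\,\phi'(\mathbf z',a).$$
For fixed $c$ we have $\sum_{(a,c)>1}1/a\le KQ^{-10}$. By (4.2) and Cauchy's inequality, adding the pairs with $(a,c)>1$ costs $\lesssim Q^{-7}\|\phi\|\|\phi'\|$. The completed sum is
$$\int_{\mathfrak m}\sum_{\mathbf z,\mathbf z'}e(\theta t)\,\overline{\hat\phi(\mathbf z,\theta)}\,\hat\phi'(\mathbf z',\theta)\,d\theta,\qquad\hat\phi(\mathbf z,\theta)=\sum_c\frac{\xi_c\,\phi(\mathbf z,c)e(\theta c)}{\psi(c)} .$$
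By Parseval's identity, $\int_0^1\sum_{\mathbf z}|\hat\phi|^2\,d\theta\le\|\phi\|^2/Y$. So it suffices to show that the matrix $(e(\theta t))_{\mathbf z,\mathbf z'}$ has norm $\lesssim Y/Q$ for $\theta\in\mathfrak m$.

Use the basis of $\Gamma$ from (T1), oriented positively. Then $t=n_1n_2'-n_2n_1'$, with $|n_i|,|n_i'|\le A_i:=2/\lambda_i$. We have $A_1A_2\lesssim Y$, and $A_i\le2Y^{3/4}$ by (G1).

Dirichlet's theorem gives a reduced fraction $u/r$ with $r\le Y/Q$ and $|\theta-u/r|\le Q/(rY)$. Since $\theta\in\mathfrak m$, we have $r>Q$. Our matrix is a submatrix of the tensor product of the matrix in (T2) with its adjoint. Its norm is therefore $O(A_1A_2/r+A_1+A_2+r)\lesssim Y/Q$. ∎

### The moment bound

For each $p\in\bigcup_s\mathcal P_s$, choose a line $\ell_p$ uniformly and independently. Let $1_x$ be the indicator that $\mathbf z\in\ell_p$ for all $p\mid\Pi$. Then $\mathbb E1_x=1/\psi(\Pi)$, and $\mathbb E1_x1_{x'}=1/\psi(Dac)$ for a move. Let $\mathsf A=\mathsf A(\boldsymbol\ell)$ be the Hermitian matrix $(1_x\mathcal K(x,x')1_{x'})$ indexed by the good states.

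**Proposition 4.4.** $\mathbb E\operatorname{tr}\mathsf A^{2T}\le H^3\,(C^KL^{1/5}/Q)^{2T}$.

*Proof.* Let $E_p$ denote averaging over $\ell_p$, and put $E_n=\prod_{p\mid n}E_p$. A function of the lines has *degree at most $d$* if it is a sum of functions each depending on at most $d$ lines. For such a function $g$,
$$\sum_p\mathbb E|(1-E_p)g|^2\le d\,\mathbb E|g|^2,\qquad\mathbb E|(1-E_n)g|^2\le\sum_{p\mid n}\mathbb E|(1-E_p)g|^2.\tag{4.3}$$
Both inequalities follow by decomposing $g$ into joint eigenfunctions of the commuting orthogonal projections $E_p$. This is the Efron–Stein decomposition [18, Ch. 8].

Consider families $\phi=(\phi_x)$ indexed by good states, where $\phi_x$ is a function of the lines $\ell_p$ with $p\nmid\Pi$. Give them the Hilbert norm
$$\|\phi\|^2=\sum_x\mathbb E\,1_x|\phi_x|^2=\sum_x\frac{\mathbb E|\phi_x|^2}{\psi(\Pi)}.$$
The matrix $\mathsf A$ acts on these families by $1_x(\mathsf A\phi)_x=\sum_{x'}1_x\mathcal K(x,x')1_{x'}\phi_{x'}$. A move involves only $K$ new lines, so this action raises the degree by at most $K$. We claim that
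$$\langle\phi,\mathsf A\phi'\rangle\lesssim L^{1/5}Q^{-1}\|\phi\|\,\|\phi'\|\quad\text{whenever }\phi,\phi'\text{ have degree at most }KT.\tag{4.4}$$

This implies the proposition. Indeed, let $\delta^x$ be the family equal to $1$ at $x$ and $0$ elsewhere. Apply (4.4) with $\phi=\mathsf A^{i+1}\delta^x$ and $\phi'=\mathsf A^i\delta^x$, for $0\le i<T$. This gives $\|\mathsf A^T\delta^x\|\le(C^KL^{1/5}/Q)^T$. Finally, $\mathbb E\operatorname{tr}\mathsf A^{2T}=\sum_x\|\mathsf A^T\delta^x\|^2$.

To prove (4.4), start from
$$\langle\phi,\mathsf A\phi'\rangle=\sum_{x,x'}\mathcal K(x,x')\,\mathbb E\big[1_x1_{x'}\overline{\phi_x}\phi'_{x'}\big].$$
For each move, split
$$\phi_x=E_a\phi_x+(1-E_a)\phi_x,\qquad\phi'_{x'}=E_c\phi'_{x'}+(1-E_c)\phi'_{x'}.$$

*The main term.* The functions $E_a\phi_x$ and $E_c\phi'_{x'}$ do not involve the lines at primes dividing $Dac$. Also $E_c\phi_x=\phi_x$ and $E_a\phi'_{x'}=\phi'_{x'}$. Hence
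$$\mathbb E\big[1_x1_{x'}\overline{E_a\phi_x}\,E_c\phi'_{x'}\big]=\frac{\mathbb E\big[\overline{E_a\phi_x}\,E_c\phi'_{x'}\big]}{\psi(Dac)}=\frac{\mathbb E\big[\overline{\phi_x}\,\phi'_{x'}\big]}{\psi(Dac)} .$$
Apply Lemma 4.3 for each value of the lines, and then Cauchy's inequality. The main term is $\lesssim Q^{-1}\|\phi\|\|\phi'\|$.

*The other terms.* Put
$$S_0=\sum_{x,x'}|\mathcal K|\,\mathbb E\big[1_x1_{x'}|E_a\phi_x|^2\big],\qquad S_1=\sum_{x,x'}|\mathcal K|\,\mathbb E\big[1_x1_{x'}|(1-E_a)\phi_x|^2\big].$$
By (4.2), $S_0\lesssim Q^3\|\phi\|^2$. To bound $S_1$, write $p=a_K$ and
$$1-E_a=(1-E_p)+E_p(1-E_b).$$

For the first part, discard the conditions at the primes dividing $b$:
$$\mathbb E\big[1_x1_{x'}|(1-E_p)\phi_x|^2\big]\le\frac1{\psi(\Pi)}\,\mathbb E\big[1_{\mathbf z'\in\ell_p}|(1-E_p)\phi_x|^2\big].$$
Sum over $x'$ inside the expectation. By Lemma 4.2(a) and (4.3), this part contributes $\lesssim TQ^{-5}\|\phi\|^2$.

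For the second part, integrate out $\ell_p$ and use Jensen's inequality:
$$\mathbb E\big[1_x1_{x'}|E_p(1-E_b)\phi_x|^2\big]\le\frac1{p\,\psi(\Pi)}\,\mathbb E\big[1_{\mathbf z'\in\ell_q\ \forall q\mid b}\,|(1-E_b)\phi_x|^2\big].$$
By Lemma 4.2(b), this part contributes
$$\lesssim Q^3\sum_x\frac1{\psi(\Pi)}\sum_b\frac{\mathbb E|(1-E_b)\phi_x|^2}{b}\lesssim TQ^{-7}\|\phi\|^2 .$$
The last step uses (4.3) and $\sum_{b:\,q\mid b}1/b\le Q^{-10}$.

Thus $S_1\lesssim TQ^{-5}\|\phi\|^2$. Reversing moves gives the same bounds for $\phi'$. By Cauchy's inequality, the three remaining terms total
$$\lesssim\big(T^{1/2}Q^{-1}+TQ^{-5}\big)\|\phi\|\,\|\phi'\|.$$
This proves (4.4). ∎

## 5. The minor arcs

Rename $\alpha,\beta$ as $\alpha_1,\alpha_2$, and their support bounds $N/P,2P$ as $M_1,M_2$, in the order for which $M_1\le M_2$. Then $M_1M_2=2N$ and $M_1\ge N^{10/K}$. One of the $\alpha_i$ is supported on primes in $(M_i/2,M_i]$.

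### Step 1: dilation

In $\mathcal D_{\mathfrak m}$ write $n=m_1m_2$ and $n'=m_1'm_2'$. By (3.1), the absolute values of all the resulting terms sum to $\lesssim NYQ^3$.

Terms with $(c,n')>1$ or $(a,n)>1$ cannot have $t=c-a$, because $(ac,N)=1$. Their absolute values therefore sum to $\lesssim NYQ^{-7}$.

For the other terms, $0<|t|\le2^{K+1}Y<P$. The gcd $(m_1,m_2')$ divides $Nt$ and is coprime to $N$, so it divides $t$. One of $m_1,m_2'$ is a prime exceeding $P$. Hence $(m_1,m_2')=1$, and likewise $(m_1',m_2)=1$.

Attach to each term a choice $\mathbf j$, and a filling of the other $K(J-1)$ positions by primes from the appropriate sets $\mathcal P_s$. There are $J^K|\mathcal A|^{J-1}$ ways to do this. Let $D$ be the product of the filling, and put
$$\mathbf v=(Dcm_1,\ m_2'),\qquad\mathbf v'=(Dam_1',\ m_2),\qquad\text{so that}\quad\det(\mathbf v,\mathbf v')=NDt.\tag{5.1}$$

Retain exactly those configurations for which $Dac$ is squarefree and $\mathbf v,\mathbf v'$ are primitive. By (2.1), the proportion of fillings for which $D$ is not squarefree, or not coprime to $acnn'$, is $\lesssim Q^{-9}$. Together with the preceding two paragraphs, this shows that discarding the other configurations changes $\mathcal D_{\mathfrak m}$ by $\lesssim NYQ^{-6}$.

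All coordinates in (5.1) are coprime to $N$. So $\mathbf v$ and $\mathbf v'$ lie in the same lattice
$$\Gamma_\sigma=\{(v_1,v_2)\in\mathbb Z^2:\ v_2\equiv\sigma v_1\ (\mathrm{mod}\ N)\},$$
for a unique $\sigma\in(\mathbb Z/N\mathbb Z)^\times$.

Let $H=2^iY^J$, with $0\le i\le KJ$, be determined by $H/Y\le D<2H/Y$. Let $\Sigma(H,\sigma)$ be $J^{-K}$ times the sum of the terms over the retained configurations with these values of $H$ and $\sigma$. Then
$$\mathcal D_{\mathfrak m}=|\mathcal A|^{1-J}\sum_{H,\sigma}\Sigma(H,\sigma)+O(C^KNYQ^{-6}).\tag{5.2}$$
For given $\sigma$ and $\Pi$, apply (T1) to the lattice $\Gamma_{\sigma\Pi}$. It gives
$$\#\{\text{primitive }(\Pi m_1,m_2)\in\Gamma_\sigma:\ 1\le m_i\le M_i\}\ll1.\tag{5.3}$$
In particular, $\Sigma(H,\sigma)\ll|\mathcal A|^{J+1}$.

### Step 2: reduced bases

Fix $H$, and put
$$U=2^{K+1}HM_1,\quad V=M_2,\quad H_1=UV/N=2^{K+2}H,\quad U_0=U/\sqrt{H_1},\quad V_0=V/\sqrt{H_1}.$$
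Then $U_0V_0=N$, $U_0\ge M_1$, and $U_0,V_0<N$.

Call $\sigma$ *exceptional* if $\Gamma_\sigma$ contains a nonzero vector with $|v_1|\le U_0/Y^2$ and $|v_2|\le V_0$. Such a vector has nonzero coordinates with $(v_1,N)=(v_2,N)=d$, say. It lies in at most $d$ of the lattices. The number of exceptional $\sigma$ is therefore at most
$$\sum_{d\mid N}d\cdot\frac{2U_0}{dY^2}\cdot\frac{2V_0}d\ll\frac{NL}{Y^2}.$$
They contribute $O(NL)$ to (5.2) for each $H$, which is negligible.

Now let $\sigma$ be nonexceptional. Apply (T1) to $\Gamma_\sigma$, using the norm $|\cdot|_*$ with unit ball $[-U,U]\times[-V,V]$. After changing signs, the basis vectors form the columns of a matrix
$$g_\sigma=\begin{pmatrix}u_1&u_2\\w_1&w_2\end{pmatrix},\qquad\det g_\sigma=N,\qquad U_0/Y^2<u_1\le U_0.$$
The bounds on $u_1$ hold because $\lambda_1\le H_1^{-1/2}$ and $\sigma$ is nonexceptional. Also $(u_1,u_2)=1$, because $(1,\sigma)\in\Gamma_\sigma$.

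Choose $\eta=2^{-i}H_1^{-1/2}$ with $\eta/2<\lambda_1\le\eta$. Then $Y^{-2}\le\eta\sqrt{H_1}\le1$, so there are $O(\log Y)$ values of $\eta$. The numbers
$$R_1=4/\eta,\qquad R_2=4H_1\eta$$
satisfy (4.1). We use the model of §4 with these parameters. It depends on $H$ and $\eta$, but not otherwise on $\sigma$.

The vectors in (5.1) satisfy $2^{-K-2}\le|\mathbf v|_*\le1$, where the lower bound comes from the prime variable. Write $\mathbf v=g_\sigma\mathbf z$. Then $\mathbf z$ is primitive, and (T1) gives
$$\|\mathbf z\|\le1,\qquad|\mathbf v|_*\le(R_1\lambda_1+R_2\lambda_2)\|\mathbf z\|\le12\|\mathbf z\|.$$
Hence $\mathbf z\in\mathcal Z$. Similarly $\mathbf v'=g_\sigma\mathbf z'$ with $\mathbf z'\in\mathcal Z$, and $\det(\mathbf z,\mathbf z')=Dt$.

For a state $x$, define $F(x)=\overline{\alpha_1(v_1/\Pi)}\,\alpha_2(v_2)$ if $(v_1,v_2)=g_\sigma\mathbf z$ is primitive and $\Pi\mid v_1$. Otherwise put $F(x)=0$. Retained configurations with nonzero coefficients correspond bijectively to moves with $F(x)F(x')\neq0$. Thus
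$$\Sigma(H,\sigma)=\sum_{x,x'}\overline{F(x)}\,\mathcal K(x,x')\,F(x').$$

For a coprime pair $\mathbf u=(u_1,u_2)$, let $\boldsymbol\ell(\mathbf u)$ be the system of lines $u_1z_1+u_2z_2\equiv0\pmod p$. Let $\boldsymbol\ell^\sigma$ be this system for the first row of $g_\sigma$. Then $F$ is supported on states with $1_x(\boldsymbol\ell^\sigma)=1$, and $\sum_x|F(x)|^2\ll|\mathcal A|^J$ by (5.3). Consequently
$$\Sigma(H,\sigma)\ll|\mathcal A|^J\,\|\mathsf A(\boldsymbol\ell^\sigma)\|+\Phi_{\rm bad}(\boldsymbol\ell^\sigma),\qquad\Phi_{\rm bad}=\sum_{x\text{ bad}}\sum_{x'}|\mathcal K(x,x')|\,1_x1_{x'}.\tag{5.4}$$

### Step 3: averaging over the lattices

A *cylinder of modulus $S$* is an event that prescribes $\ell_p$ for each prime $p$ dividing the squarefree number $S$. It has probability $1/\psi(S)$.

**Lemma 5.1.** *Let $\Phi\ge0$ be a linear combination of indicators of cylinders. Suppose that each modulus, and the sum of the absolute values of the coefficients, is at most $\exp(L^{0.8})$. Then, summing over the nonexceptional $\sigma$ with given $H$ and $\eta$,*
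$$\sum_\sigma\Phi(\boldsymbol\ell^\sigma)\ll NL\,\mathbb E\Phi+N\exp(-L^{0.9}).$$

*Proof.* Put $V_1=\eta V\in[V_0/Y^2,V_0]$ and $U_2=2N/V_1\in[2U_0,2U_0Y^2]$. Then
$$|w_1|\le V_1,\qquad|u_2|\le U_2,\qquad w_1\equiv-N\bar u_2\pmod{u_1}.$$
The triple $(u_1,u_2,w_1)$ determines $\sigma$.

Fix a Schwartz function $\Xi\ge1_{[-1,1]}$ whose Fourier transform is supported in $[-1,1]$. By positivity, our sum is at most $\sum_{\mathbf u}W(\mathbf u)\Phi(\boldsymbol\ell(\mathbf u))$. Here $\mathbf u$ runs over the coprime pairs with $U_0/Y^2<u_1\le U_0$ and $|u_2|\le U_2$, and
$$W(\mathbf u)=\sum_{w\equiv-N\bar u_2\ (u_1)}\Xi\Big(\frac w{V_1}\Big)=\frac{V_1}{u_1}\sum_j\hat\Xi\Big(\frac{jV_1}{u_1}\Big)e\Big(-\frac{jN\bar u_2}{u_1}\Big)$$
by Poisson summation.

A cylinder of modulus $S$ corresponds to $\varphi(S)$ classes $\mathbf u\bmod S$, each with $(u_1,u_2,S)=1$. We sum $W$ over one such class.

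*The term $j=0$.* Let $y\le U_0$. By Möbius inversion, the number of coprime pairs in the class with $0<u_1\le y$ and $|u_2|\le U_2$ is
$$\frac{2yU_2}{\zeta(2)\varphi(S)\psi(S)}+O(U_2L).$$
Partial summation shows that $j=0$ contributes
$$\frac{W_0}{\varphi(S)\psi(S)}+O\Big(\frac{NLY^2}{U_0}\Big),\qquad W_0=\frac{8\,\hat\Xi(0)\,N\log Y}{\zeta(2)} .$$

*The terms $j\ne0$.* Since $M_1\le M_2$, these have $|j|\le U_0/V_1\le Y^2U/V\le H^2$. They occur only if $V_1\le U_0$, and then $V_1\le N^{1/2}$.

Detect the class of $u_2$ by additive characters and apply (T3). Recall that $H,Y=N^{o(1)}$. The contribution is at most
$$N^{o(1)}V_1U_0^{-1/2}\max_j\sum_{u_1\le U_0}(jN,u_1)\le N^{o(1)}V_1U_0^{1/2}\le N^{3/4+o(1)} .$$

Since $U_0\ge\exp(L^{0.99})$, each cylinder has total weight $W_0/\psi(S)+O(SN\exp(-L^{0.98}))$. Summing over the cylinders in $\Phi$ proves the lemma. ∎

### Step 4: conclusion

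The function $\operatorname{tr}\mathsf A^{2T}$ is nonnegative. It is a sum over at most $H^{6T}$ closed walks. Each walk contributes either zero or a cylinder of modulus at most $H^{4T}$, with coefficient of absolute value at most $1$. Since $T\log H\ll L^{3/4}$, Lemma 5.1 applies.

By Hölder's inequality, Proposition 4.4 and the bound $(LH^3)^{1/(2T)}\ll1$,
$$\sum_\sigma\|\mathsf A(\boldsymbol\ell^\sigma)\|\le N\Big(\frac1N\sum_\sigma\operatorname{tr}\mathsf A(\boldsymbol\ell^\sigma)^{2T}\Big)^{1/(2T)}\lesssim\frac{NL^{1/5}}Q .$$

Lemma 4.1 and (4.2) give $\mathbb E\Phi_{\rm bad}\lesssim|\mathcal A|^JQ^3/B$. So Lemma 5.1 gives $\sum_\sigma\Phi_{\rm bad}(\boldsymbol\ell^\sigma)\lesssim|\mathcal A|^JN/Q$.

There are $\lesssim L^{1/2}$ pairs $(H,\eta)$. Hence (5.2) and (5.4) yield $\mathcal D_{\mathfrak m}\lesssim NYL/Q$. With (3.2) and Proposition 3.1, this proves (2.3) and Theorem 4. ∎

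## 6. Proof of Theorem 1

Put $\nu=1$ if $N$ is even and $\nu=2$ if $N$ is odd. For even $n$, let
$$\mathfrak S(n)=\prod_{p\mid n}\frac p{p-1}\prod_{p\nmid n}\Big(1-\frac1{(p-1)^2}\Big),\qquad\text{so that}\quad1\ll\mathfrak S(n)\ll\log n .$$
For a parameter $z$, let $\rho$ be the indicator of the integers coprime to $N$ with no prime factor $p\le z$. Put $V(z)=\prod_{p\le z}(1-1/p)$.

Let $w_b(n)=\log q$ if $n=N-bq$ with $q$ prime, and $w_b(n)=0$ otherwise. Put $c_b=\mathfrak S(bN)/b$.

**Lemma 6.1.** *Suppose $(b,N)=1$ and $bN$ is even. Suppose also that $X=N/b\ge\exp(L^{0.9})$ and $\exp(\sqrt L)\le z\le X^{2/\log L}$. Let $I$ range over subintervals of $(0,N)$. Then for every fixed $A$,*
$$\sum_{n\in I,\ d\mid n}\rho(n)=\frac{|I|V(z)}d+O_A\Big(\frac N{dL^A}\Big)\qquad(d\le X^{1/3},\ \rho(d)=1),\tag{6.1}$$
$$\sum_{d\le X^{1/3}}\max_I\Big|\sum_{n\in I,\ d\mid n}\rho(n)\big(w_b(n)-c_b\big)\Big|\ll_AXL^{-A}.\tag{6.2}$$

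*Proof.* We use (T4) at level $z^u=X^{1/10}$. Then $u\ge(\log L)/20$, so $u^{-u/2}\ll_AL^{-A}$. This gives (6.1), since the primes $p\mid N$ with $p>z$ affect at most $NL/(dz)$ terms.

In (6.2), only $d$ with $\rho(d)=1$ contribute. If $(d,b)>1$, then $w_b$ vanishes on multiples of $d$. Such $d$ contribute $O(XL^3/z)$ in total.

Now suppose $(d,b)=1$. Primes $q\mid N$ contribute $O(L)$ for each $d$. For the other primes $q$, the number $N-bq$ is coprime to $bN$. So we need only sift by the primes $p\le z$ with $p\nmid bN$. These are odd and have density $1/(p-1)$.

The remainders involve primes $q<X$ in reduced classes to distinct moduli at most $X^{1/3+1/10}$. Their total is acceptable by the Bombieri–Vinogradov theorem. The main term is
$$\frac{|I|}{b\varphi(d)}\prod_{p\le z,\ p\nmid bN}\frac{p-2}{p-1}=c_b\frac{|I|V(z)}{d}\big(1+O(L/z)\big).$$
Comparing this with (6.1) proves (6.2). ∎

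**Theorem 6.2.** *Let $R(N;b)=\sum_{p+bq=N}\log p\log q$. For fixed $K\ge250$ and any admissible system,*
$$\sum_{a\in\mathcal A}\Big|R(N;\nu a)-\mathfrak S(\nu aN)\frac N{\nu a}\Big|\ll_KNL^{4-K/50}.$$

*Proof.* Take $z=N^{1/\log L}$, $U=N^{1/7}$ and $b=\nu a$. By the prime number theorem,
$$R(N;b)-c_bN=\sum_{n<N}\Lambda(n)\rho(n)\big(w_b(n)-c_b\big)+O_A(XL^{-A}).$$
Errors of this size are harmless, since $\sum_a1/a\le1$. Insert Vaughan's identity
$$\Lambda=\Lambda_{\le U}+\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*1*\Lambda_{>U}.$$
The first term is negligible. The next two contribute $O_A(XL^{-A})$, by (6.2) and partial summation.

The last term, multiplied by $\rho$, equals $\gamma*(\rho\Lambda_{>U})$, where $\gamma=(\rho\mu_{>U})*\rho$. The function $\gamma$ vanishes on $[1,U]$. An integer $m\le N$ with $\rho(m)=1$ has at most $\log L$ prime factors, so $|\gamma(m)|\le2^{\log L}\le L$.

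At most $N/z$ integers below $N$ are divisible by the square of a prime exceeding $z$. So we may restrict $\Lambda_{>U}$ to primes, at a total cost of $O(YNL^4/z)$.

We next show that
$$\sum_{m\le y}\gamma(m)\ll_AyL^{-A}\qquad(y\le N).\tag{6.3}$$
It suffices to prove that $\sum_{m\le y}\rho(m)\mu(m)\ll_AyL^{-A}$ for $U\le y\le N$. Write $\rho\mu=\mu*1_{\mathcal E}$, where $\mathcal E$ consists of the integers whose prime factors are at most $z$ or divide $N$. For $l\in\mathcal E$ with $l\le\sqrt y$, use the prime number theorem for $\mu$. For the other $l$, Rankin's trick with $\epsilon=A'/\log z$ gives, for any fixed $A'$,
$$\sum_{l\in\mathcal E,\ l>\sqrt y}\frac1l\le y^{-\epsilon/2}\prod_{p\in\mathcal E}(1-p^{\epsilon-1})^{-1}\ll_{A'}L^{1-A'/14}.$$
This proves (6.3). In particular, the remaining term involving $c_b$ is negligible.

It remains to bound, for suitable signs $\xi_a$,
$$\sum_q\log q\sum_a\xi_a\sum_{\substack{pm=N-\nu aq\\p>U,\ p\nmid N}}\gamma(m)\log p .$$
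Split $p$ into $O(L)$ ranges $(P,2P]$ with $U\le P\le N/U$. Remove $\log p$ by partial summation, at the cost of a factor $O(L)$.

The function $\alpha=L^{-1}\gamma1_{[1,N/P]}$ satisfies (2.2). For $d=1$ this is (6.3), and for $1<d\le Q<z$ the sum vanishes. Theorem 4, with $h=\nu q$, gives the bound $O(NL^{4-K/50})$. ∎

For the standard system, (2.1) shows that the main terms in Theorem 6.2 sum to $\gg_KN(\log L)^{-K}$. The error is $O_K(N/L)$. So $R(N;\nu a)>0$ for some $a\in\mathcal A$.

Taking $K=250$ gives $\nu a\le L^{187500}$. Taking $K=k-1$, with $N$ even, gives the second assertion of Theorem 1. ∎

## 7. Proof of Theorem 2

Put
$$Z=\exp(L^{199/200}),\qquad z=\exp(\sqrt L),\qquad k=\lceil2L^{1/200}\rceil,\qquad K=\lfloor L^{1/150}\rfloor ,$$
and use the standard system. Then $k=o(K)$ and $Q<z$. By (2.1), $\sum_{a\in\mathcal A}1/a\ge L^{-K/140}$.

Let $\mathcal S$ be the set of integers $m$ with $\rho(m)=1$ and no prime factor above $Z$. If $N^{1/2}\le y\le N$ and $yL^{-2K}\le\Delta\le y$, then
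$$|\mathcal S\cap(y,y+\Delta]|\ge\Delta L^{-2k}.\tag{7.1}$$
To see this, choose primes $p_1,\dots,p_{k-1}\in(y^{1/k},2y^{1/k}]$, and then a prime $p_k$ with $p_1\cdots p_k\in(y,y+\Delta]$, none dividing $N$. All these primes lie in $(z,Z]$. By the prime number theorem, there are at least $\Delta/(Lp_1\cdots p_{k-1})$ choices of $p_k$, and each sum $\sum1/p_i$ is at least $1/L$. Each product arises at most $k!\le L^k$ times. This proves (7.1).

**A smooth substitute for $\rho$.** Let $P=N^{10/K}$ and $M=N/P$. Let $\beta$ be the indicator of the primes in $(P,2P]$ not dividing $N$, and put $\gamma_0=\rho1_{(M/8,M]}$.

Cut $(M/8,M]$ into $\lceil L^{3K/2}\rceil$ equal intervals. On each interval, let $\gamma_1$ be constant on $\mathcal S$ and zero off $\mathcal S$, with the same sum as $\gamma_0$. Put $\gamma_1=0$ outside $(M/8,M]$. By (7.1), $0\le\gamma_1\le2L^{2k}$.

The function $\alpha=(\gamma_1-\gamma_0)/(2L^{2k})$ satisfies the hypotheses of Theorem 4. Indeed, its partial sums vanish at the endpoints of the intervals, and it vanishes on multiples of any $d$ with $1<d\le Q$.

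Let $\mathcal S'=\mathcal S\cap(N/(YZ),\,2N/(YZ)]$. For $i=0,1$ define
$$\Sigma_i=\sum_{a\in\mathcal A}\sum_{s\in\mathcal S'}\sum_q(\gamma_i*\beta)(N-\nu asq)\log q .$$
For $h\le N$ we have $\sum_{\nu sq=h}\log q\le L$. So Theorem 4 gives
$$|\Sigma_1-\Sigma_0|\le2NL^{2k+1-K/50}.\tag{7.2}$$

**A lower bound for $\Sigma_0$.** Fix $b=\nu as$. Then $X=N/b$ lies in $[2^{-K-2}Z,Z]$. Hence Lemma 6.1 applies, and $z<P<2P\le X^{1/3}$.

For $N/4<n<N$ we have $(\gamma_0*\beta)(n)=\rho(n)\sum_{p\mid n}\beta(p)$. By positivity and Lemma 6.1,
$$\sum_n(\gamma_0*\beta)(n)w_b(n)\ge\frac34c_bNV(z)\sum_p\frac{\beta(p)}p-O(XL^{-3})\gg XL^{-3/2}.$$
Summing over $a$ and $s$, and using (7.1), gives
$$\Sigma_0\ge NL^{-K/140-2k-2}.$$

Since $k=o(K)$, this exceeds the right side of (7.2). Therefore $\Sigma_1>0$, and
$$N=pm+\nu asq$$
for some $m,s\in\mathcal S$, $p\le2P$, $a\in\mathcal A$ and $q<Z$. Neither summand has a prime factor above $Z$. ∎

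## 8. Proof of Theorem 3

Let $S(N)=\sum_{n<N,\ (n,N)=1}\lambda(n)\lambda(N-n)$. The sum in Theorem 3 equals $\sum_{d\mid N}S(d)$, and $\sum_{d\mid N}\varphi(d)=N$. So it suffices to prove that $S(N)=o(\varphi(N))$.

Fix $K\ge250$. Let $\mathcal Q_0$ be the set of primes in $(N^{10/K},N^{1/4}]$ not dividing $N$. For $1\le s\le K$, let $\mathcal Q_s$ be the set of primes $p\nmid N$ with
$$(\log L)^{2s}<\log p\le(\log L)^{2s+1}.$$
Put
$$\mathcal L_s=\sum_{p\in\mathcal Q_s}\frac1p,\qquad\omega_s(n)=\frac{\#\{p\in\mathcal Q_s:\ p\mid n\}}{\mathcal L_s},\qquad\mathcal W=\omega_1\cdots\omega_K .$$
Then $\mathcal L_0=\log(K/40)+o(1)$, and $\mathcal L_s\to\infty$ for $s\ge1$.

Let $\mathbb E$ now denote the average over $n<N$ coprime to $N$. If $(d,N)=1$, the number of these $n$ divisible by $d$ is $\varphi(N)/d+O(\tau(N))$. Expanding the squares therefore gives
$$\mathbb E(\omega_0-1)^2\le\frac1{\mathcal L_0}+o(1),\qquad\mathbb E(\mathcal W-1)^2\le\prod_{s=1}^K\Big(1+\frac1{\mathcal L_s}\Big)-1+o(1)=o(1).$$
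By Cauchy's inequality and the symmetry $n\mapsto N-n$,
$$\mathbb E\,\big|\omega_0(n)\mathcal W(N-n)-1\big|\le\mathcal L_0^{-1/2}+o(1).\tag{8.1}$$

Insert the weight $\omega_0(n)\mathcal W(N-n)$ into $S(N)$. The weighted sum is
$$-\frac1{\mathcal L_0\cdots\mathcal L_K}\sum_{h\ge1}\lambda(h)\sum_{a\in\mathcal Q_1\cdots\mathcal Q_K}\lambda(a)\sum_{\substack{pm=N-ah\\p\in\mathcal Q_0,\ (m,N)=1}}\lambda(m).$$
Split each $\mathcal Q_s$ into dyadic ranges. This gives $O_K(L^2)$ sums, each associated with an admissible system. In each sum we take $\xi_a=\lambda(a)$ for the products that occur and $\xi_a=0$ otherwise. We take $\alpha(m)=\lambda(m)1_{(m,N)=1}$ for $m\le N/P$.

Condition (2.2) follows from complete multiplicativity, the prime number theorem for $\lambda$, and the identity
$$\sum_{m\le y,\ (m,N)=1}\lambda(m)=\sum_{l\mid N}\mu^2(l)\sum_{m\le y/l}\lambda(m).$$
By Theorem 4, the weighted sum is $O_K(NL^{2-K/50})=o(\varphi(N))$. With (8.1), this gives
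$$\limsup_{N\to\infty}\frac{|S(N)|}{\varphi(N)}\le\big(\log(K/40)\big)^{-1/2}.$$
Letting $K\to\infty$ completes the proof. ∎
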